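\documentclass[10pt]{amsart}
\usepackage{a4wide,amssymb,amsmath}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}[Definition]{Remark}
\newtheorem{Question}[Definition]{Question}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\newenvironment{Quoted}[1]{\par\smallskip{\bf #1.}\itshape}{\par\smallskip}
\newcommand{\PP}{\mathbb P}\newcommand{\Aff}{\mathbb A}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}
\newcommand{\Sym}{\mathfrak S}\newcommand{\Br}{\mathfrak B}
\newcommand{\Mod}{{\rm Mod}}\newcommand{\Gr}{{\rm Gr}}\newcommand{\Hom}{{\rm Hom}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
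\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\OO}{\mathcal O}
\newcommand{\Xaff}{X^{\rm aff}}\newcommand{\Caff}{C^{\rm aff}}
\newcommand{\Xgalaff}{X_{\rm gal}^{\rm aff}}
\newcommand{\mer}{\mathsf m}\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Braid Monodromy Groups of Generic Projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the braid monodromy group of the branch curve of a generic projection of a smooth surface: it consists of all liftable braids whose lift lies in the monodromy group of a Lefschetz pencil. This holds for every embedding of codimension at least two, apart from certain surfaces swept out by plane curves. For sufficiently ample embeddings of simply connected surfaces we give explicit generators and decide when all liftable braids occur. The proof rests on a monodromy theorem for Severi varieties. As an application, we answer Liedtke's question on fundamental groups of Galois closures.
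\end{abstract}
\maketitle

\section*{Introduction}

Let $X\subset\PP^N$ be a smooth complex surface of degree $n$, and let $D\subset\PP^2$ be the branch curve of a generic projection. Moishezon \cite{mo} proposed to study $X$ through the braid monodromy of $D$. The hope was that the groups derived from it would separate surfaces which the classical invariants cannot tell apart.

Most of the work has gone into $\pi_1(\Aff^2-D)$ and into one of its subquotients, the fundamental group of the Galois closure. The examples computed by Moishezon, Teicher, Robb and others turned out to be small. Auroux, Donaldson, Katzarkov and Yotov \cite{adky} conjectured that this is the rule. Liedtke \cite{li} computed the fundamental group of the affine Galois closure modulo a subgroup $\Caff$, and asked whether $\Caff$ is trivial.

Behind all these groups lies a finer invariant, the {\em braid monodromy group} $\Gamma$. It is a subgroup of the braid group $\Br_d$, where $d=\deg D$. It determines $\pi_1(\Aff^2-D)$ and, given the covering, the monodromy group of the hyperplane sections. A version of it for coverings of the quadric was used by Catanese, L\"onne and Wajnryb \cite{clw} to distinguish factorisations whose Lefschetz fibrations are equivalent. For generic projections we know of no general result on the size of $\Gamma$.

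In this article we determine $\Gamma$. We begin with two consequences. A braid is {\em liftable} if it preserves the $n$-sheeted covering of a general line. The liftable braids form a subgroup $B$ of finite index in $\Br_d$. It contains $\Gamma$, and up to conjugacy it depends on $n$ and $d$ only.

\begin{Quoted}{Corollary \ref{full}}
Let $X$ be simply connected and embedded by $|\cL|$, where $\cL$ is a product of seven very ample line bundles. Then $\Gamma=B$ if and only if $K_X$ and $\cL$ are part of a basis of $H^2(X,\ZZ)$.
\end{Quoted}

\begin{Quoted}{Corollary \ref{liedtke}}
The group $\Caff$ is trivial for every good generic projection in the sense of \cite{li}. For these projections, $\pi_1(\Aff^2-D)$ is virtually solvable if and only if $\pi_1(X)$ is.
\end{Quoted}

To state the main theorem, let $\Sigma$ be a hyperplane section with small discs removed around the $n$ base points of a Lefschetz pencil. Lifting braids defines a homomorphism $\lambda:B\to\Mod(\Sigma)$, and $M:=\lambda(\Gamma)$ is the monodromy group of the pencil. An arc between two branch points has {\em type} $1$, $2$ or $3$ according to whether the transpositions at its ends are equal, are disjoint, or share one letter. Only arcs of type $2$ can vanish at a node of $D$, and only arcs of type $3$ at a cusp. We show that there is no other constraint.

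We have to leave out the {\em exceptional} surfaces of Definition \ref{exceptional}. Each of them lies in $\PP^3$ or contains infinitely many plane curves of degree at least $2$. No further ampleness is needed.

\begin{Quoted}{Theorem \ref{main}}
If $X$ is not exceptional, then every arc of type $2$ vanishes at a node of $D$, every arc of type $3$ vanishes at a cusp of $D$, and
$$\Gamma\,=\,\lambda^{-1}(M).$$
\end{Quoted}

For simply connected surfaces and sufficiently ample $\cL$, Banerjee and Salter \cite{bs} have computed the image of $M$ in the mapping class group of the closed curve, following work of Cr\'etois--Lang and Salter \cite{sa} on toric surfaces. Combining their result with ours, we obtain a converse to the theorem of Zariski and van~Kampen.

\begin{Quoted}{Theorem \ref{explicit}}
Let $X$ and $\cL$ be as in Corollary \ref{full}. The half twist along a non-separating arc of type $1$ lies in $\Gamma$ if and only if the meridians at its ends agree in $\pi_1(\Aff^2-D)$, and this is a homological condition. These half twists generate $\Gamma$ together with the squares and cubes belonging to all arcs of type $2$ and $3$.
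\end{Quoted}

This is the only place, apart from Corollary \ref{full}, where the preprint \cite{bs} is used. We do not degenerate $X$. Instead we compare $D$ with the dual curve of a plane model of a hyperplane section. This model can be deformed without regard to $X$, and the main step is to show that these deformations have as much monodromy as possible.

\begin{Quoted}{Theorem \ref{severi}}
For $g\leq\binom{n-2}{2}$, the fundamental group of the Severi variety of nodal plane curves of degree $n$ and genus $g$, in general position with respect to a projection to $\PP^1$, surjects onto the fundamental group of the Hurwitz space.
\end{Quoted}

For most $g$ the Severi variety has much smaller dimension than the Hurwitz space, so this does not follow from dominance. Complements of dual curves were studied by Dolgachev and Libgober \cite{dl}, and their relation to branch curves by Shimada \cite{sh}.

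These results have the following meaning for Moishezon's programme.
\begin{itemize}
\item The group $\Gamma$ knows no more about $X$ than the monodromy group of a pencil. It can be the same for surfaces that are not homeomorphic (Section \ref{examples}).
\item Finer information has to come from the Hurwitz class of the braid monodromy factorisation, which we do not determine.
\end{itemize}

Section \ref{projections} contains the reduction to dual curves. Section \ref{liftable} deals with the group $B$ and the kernel of $\lambda$, and Section \ref{severisection} with Severi varieties. We compute $\Gamma$ in Section \ref{mainsection}, apply this to fundamental groups in Section \ref{pionesection}, and close with examples in Section \ref{examples}.

\section{Generic projections and their braid monodromy}\label{projections}

\subsection*{Vanishing arcs}
Let $D\subset\PP^2$ be a reduced curve of degree $d$ with at worst nodes and ordinary cusps. Let $\ell$ be a line and $o\in\ell-D$. We call $(D,o,\ell)$ {\em generic} if $\ell$ meets $D$ in $d$ points and every line through $o$ meets $D$ in at least $d-1$ points.

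An {\em arc} is an isotopy class of embedded intervals in $\ell-o\cong\Aff^1$ that meet $D$ exactly in their ends. We write $\sigma_c\in\Br_d$ for the half twist along an arc $c$. Move $\ell$ through transversal lines containing $o$ until it becomes non-transversal. An arc that is contracted in this way is called {\em vanishing}. It vanishes at a tangency, a node or a cusp, and the local monodromy is $\sigma_c$, $\sigma_c^2$ or $\sigma_c^3$, respectively. These braids generate the {\em braid monodromy group}, which contains the full twist.

Take a general line through $o$ as the line at infinity. By the theorem of Zariski and van~Kampen, $\pi_1(\Aff^2-D)$ is the largest quotient of the free group $\pi_1(\ell-o-D)$ on which the braid monodromy group acts trivially.

\begin{Remark}\label{deform}
In a family of generic triples with constant numbers of nodes and cusps, the non-transversal lines through $o$ stay distinct. Hence transport along a path in such a family preserves the vanishing arcs of each of the three kinds.
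\end{Remark}

\subsection*{Simple coverings}
Let $x:C\to\PP^1$ be a connected, simply branched covering of degree $n\geq3$ and genus $g$, with simple poles $P=\{p_1,\dots,p_n\}$. It has $d=2n+2g-2$ branch points. Such coverings, with numbered poles, form the Hurwitz space $\cH_g$.

Let $\Sigma\subset C$ be the preimage of a large disc. We choose a base point $b$ on the boundary of the disc, with preimages $b_1,\dots,b_n$. A {\em path} is an embedded path from $b$ to a branch point that avoids the other branch points. A path $a$ has a meridian, whose monodromy $(i\,j)\in\Sym_n$ is the {\em label} of $a$. The two lifts of $a$ that end at the ramification point form an interval $\alpha(a)\subset\Sigma$ from $b_i$ to $b_j$. A {\em basis} is a system of $d$ paths that meet only in $b$. The group $\Br_d$ permutes the bases transitively. We use the theorem of Clebsch and Hurwitz in the following form \cite{kl}.
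\begin{itemize}
\item[(CH)] Two tuples of transpositions, each generating $\Sym_n$, lie in the same braid orbit if they have the same length and the same product.
\end{itemize}

In particular $\cH_g$ is connected. Its fundamental group is the group $B\subset\Br_d$ of {\em liftable} braids, those which preserve all labels. We have the lifting homomorphism
$$\lambda\,:\,B\,\to\,\Mod(\Sigma),$$
where mapping classes fix the boundary pointwise. An arc $c$ has {\em type} $e=1$, $2$ or $3$ if the two transpositions describing the covering over a neighbourhood of $c$ are equal, are disjoint, or share one letter. Then $\sigma_c^e$ is the first liftable power of $\sigma_c$. For $e=2,3$ the preimage of this neighbourhood consists of discs, so $\lambda(\sigma_c^e)=1$. For $e=1$ the preimage of $c$ contains a simple closed curve $v_c$, and $\lambda(\sigma_c)$ is the Dehn twist $T_{v_c}$. We call $c$ {\em non-separating} if $v_c$ is.

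Let $\rho_a\in\Br_d$ be the braid that moves the end of a path $a$ out along $a$, once around all other branch points, and back. Suppose a homomorphism from the free group sends the boundary loop to a central element. Then $\rho_a$, taken with the appropriate orientation, conjugates this homomorphism by the meridian of $a$.

\subsection*{Generic projections}
From now on $X\subset\PP^N$ is a smooth, connected, non-degenerate surface of degree $n$ and sectional genus $g$, and $\cL=\OO_X(1)$. Let $V$ be the space of linear forms, and let $H_s$ be the divisor of $s\in V$. We choose general forms $s_0,\dots,s_3$ and put $f=(s_0:s_1:s_2):X\to\PP^2$. By \cite[Theorem 1.1]{cf}, the branch curve $D$ is irreducible and has only nodes and cusps. Over a node lie two simple ramification points, and over a cusp lies one double ramification point.

We take $\ell=\{s_0=0\}$ and $o=\{s_0=s_1=0\}$, and we put $\Xaff=X-H_{s_1}$. The notation above applies to $C=H_{s_0}$ and $x=s_2/s_1$. The braid monodromy group $\Gamma$ of $D$ lies in $B$. Arcs that vanish at tangencies, nodes and cusps have type $1$, $2$ and $3$. Those of type $1$ give the set $\cV$ of vanishing cycles in $\Sigma$ of the Lefschetz fibration $s_0/s_1:\Xaff\to\Aff^1$. Thus $M=\lambda(\Gamma)$ is the monodromy group of this fibration.

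\begin{Definition}\label{exceptional}
The surface $X$ is {\em exceptional} if $N\leq3$, or if the hyperplanes with $\deg(H_s-H_{s,\rm red})\geq2$ form a set of codimension at most $3$ in $\PP(V)$.
\end{Definition}

\begin{Lemma}\label{planecurves}
An exceptional surface with $N\geq4$ carries infinitely many effective divisors of degree at least $2$ that lie in planes.
\end{Lemma}
\begin{proof}
Let $Y$ be an irreducible family of such hyperplanes of codimension exactly $3$. Let $s\in Y$ be general and put $F_s=H_s-H_{s,\rm red}$. Differentiating a local factorisation of $s$ shows that all forms in the embedded tangent space of $Y$ at $s$ vanish on $F_s$. So $F_s$ spans the plane dual to this tangent space. If $F_s$ did not move, then $Y$ would be dense in the system of all hyperplanes through this plane, and the plane would be tangent to $X$ along $F_s$. This contradicts Zak's theorem that the Gauss map is finite \cite[Section 7]{fl}.
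\end{proof}

If a pencil $W\in\Gr(2,V)$ has finitely many base points on $X$, we call $n$ minus their number the {\em defect} of $W$. The points of the plane $\PP^2$ above are the pencils contained in the net $\langle s_0,s_1,s_2\rangle$.

\begin{Lemma}\label{defect}
Assume that $X$ is not exceptional.
\begin{enumerate}
\item The pencils of defect at least $3$ have codimension at least $3$ in $\Gr(2,V)$.
\item The nets containing infinitely many pencils of defect at least $2$ have codimension at least $2$ in $\Gr(3,V)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $Z$ be an irreducible family of pencils of defect at least $2$, of codimension $k$. Put $I_Z=\{(W,E)\,|\,W\in Z,\ W\subset E\}$. This variety is irreducible of dimension $\dim\Gr(3,V)+2-k$. We claim that it dominates $\Gr(3,V)$ if $k\leq2$.

Suppose it does not, and let $W\in Z$ be general. The conormal space of $Z$ at $W$ is a $k$-dimensional subspace of $\Hom(V/W,W)$. The differential of $I_Z\to\Gr(3,V)$ is nowhere surjective, which means that every vector of $V/W$ is killed by some non-zero conormal vector. So $k=2$, and a basis $\xi_1,\xi_2$ of the conormal space satisfies $\xi_1(e)\wedge\xi_2(e)=0$ for all $e$. Two independent linear maps with this property have the same one-dimensional image $\CC s\subset W$. Therefore
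$$T_WZ\,=\,\{\varphi\in\Hom(W,V/W)\,|\,\varphi(s)\in V'\}$$
for a subspace $V'\subset V/W$ of dimension $N-3$.

Let $Y\subset\PP(V)$ be the image of $W\mapsto[s]$. Its tangent space at $s$ has image $V'$ in $V/W$. So either $\dim Y=N-3$, or $\dim Y=N-2$ and the line $\PP(W)$ is tangent to $Y$. The second case would give $\dim Z\leq2N-5$, whereas $\dim Z=2N-4$. In the first case, counting dimensions shows that the general line through a general point $s$ of $Y$ belongs to $Z$. Its defect is $\deg(H_s-H_{s,\rm red})$, so $X$ is exceptional. This proves the claim.

A general net contains finitely many pencils of defect $2$ and none of larger defect. This gives (1). It also shows that $k\geq2$, and that $I_Z\to\Gr(3,V)$ is generically finite for $k=2$. In every case the positive-dimensional fibres fill a set of dimension less than $\dim\Gr(3,V)$, and (2) follows.
\end{proof}

For $N\geq4$, the map $(s_1:s_2:s_3)$ sends $C$ birationally onto a nodal plane curve. Let $C^\vee$ be its dual curve. The lines of the dual plane through $o^\vee=[s_1]$ are, with one exception, the lines $\ell_z=\PP\langle s_1,s_2+zs_3\rangle$. The points of $\ell_z\cap C^\vee$ are the branch points of the function $x_z=(s_2+zs_3)/s_1$ on $C$. In particular, arcs for $(C^\vee,o^\vee,\ell_0)$ are the same thing as arcs for $(D,o,\ell)$.

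\begin{Proposition}\label{compare}
If $X$ is not exceptional, then $(C^\vee,o^\vee,\ell_0)$ is generic, and every arc that vanishes at a node or cusp of $C^\vee$ is a vanishing arc of $D$.
\end{Proposition}
\begin{proof}
The dual plane is a general translate of a plane in $\Gr(2,V)$. By Lemma \ref{defect} and Kleiman's theorem, it contains no pencil of defect at least $3$. So the singular points of $C^\vee$ come from ordinary bitangents and ordinary flexes, and are nodes and cusps. The triple is generic because $s_1$ and $s_2$ are general.

Let $c$ vanish at a node or cusp along a route from $0$ to $z_0$ in the $z$-line. The form $s_2+z_0s_3$ vanishes at no point of $P$, since otherwise $\ell_{z_0}$ would be tangent to $C^\vee$. For $(u,z)$ near $(0,z_0)$, consider the function $x_z$ on the smooth curve $\{s_0=us_1\}$. Exactly two of its branch points are close to each other. They coincide along an analytic curve through $(0,z_0)$.

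The nets $\langle s_0,s_1,s_2+zs_3\rangle$ form a general line in $\Gr(3,V)$. By Lemma \ref{defect}(2), our analytic curve therefore does not contain $\{z=z_0\}$. So for every $z_1\neq z_0$ near $z_0$, it has a point $(u_1,z_1)$ with $u_1$ small and non-zero.

Let $D_z$ be the branch curve of the net with parameter $z$. For general $z_1$ near $z_0$, we have shown that the transport of $c$ to $z_1$ is a vanishing arc of $D_{z_1}$. Outside a finite set of values of $z$, the triples $(D_z,o,\ell)$ form a family as in Remark \ref{deform}. We move the route off this set and transport back to $D_0=D$.
\end{proof}

\section{Liftable braids}\label{liftable}

This section does not involve $X$. Generators of $B$ and of $\ker\lambda$ were found by Birman and Wajnryb \cite{bw} in degree $3$ and by Apostolakis \cite{ap} in degree $4$. Generators of $B$ in all degrees are given in \cite{ww}. We prove what we need in the form in which it will be used.

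\subsection*{A connected graph}
Let $\cT$ be the graph whose vertices are the non-separating arcs of type $1$. Two arcs $c$, $c'$ are joined by an edge if they are disjoint, ends included, and $C-v_c-v_{c'}$ is connected.

\begin{Lemma}\label{transitive}
The group $B$ acts transitively on the arcs of type $2$, on the arcs of type $3$, on the vertices of $\cT$, and on the oriented edges of $\cT$.
\end{Lemma}
\begin{proof}
Choose a basis whose first two paths together form the given arc. In the case of an edge, let the next two form the second arc. The remaining labels generate $\Sym_n$. For type $1$ this is the non-separation condition. For the other types they generate a group that contains the product $t_1t_2$ of the first two labels. Being generated by transpositions, it contains $t_1$ and $t_2$.

The braids $\rho_a$ of the remaining paths preserve the arcs and conjugate all labels simultaneously. Moving an arc of type $1$ around one of the remaining points conjugates its two labels and changes nothing else. So we can bring the labels of the given arcs into a normal form. We then apply (CH) to the others.
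\end{proof}

\begin{Proposition}\label{connected}
For $g\geq3$ the graph $\cT$ is connected.
\end{Proposition}
\begin{proof}
For a basis $a_1,\dots,a_d$, the intervals $\alpha(a_i)$ form a graph onto which $\Sigma$ retracts. For a set $S$ of edges, let $\Delta_S$ be a thin disc around the corresponding paths. Then $x^{-1}(\Delta_S)$ retracts onto the subgraph with edge set $S$.

If $Z$ is a circuit, then $x^{-1}(\Delta_Z)$ consists of an annulus and discs. Its boundary monodromy has two cycles on the sheets of the annulus. So it is also the product of minimal factorisations of these two cycles and two copies of a transposition linking them. By (CH), the disc $\Delta_Z$ contains an arc $c$ of type $1$ with $[v_c]=\pm[Z]$. The same reasoning applies inside any disc $\Delta\subset\PP^1$ whose boundary avoids the branch points. Thus $H_1(x^{-1}\Delta)$ is spanned by curves $v_c$ with $c\subset\Delta-\infty$.

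Suppose that $b_1(x^{-1}\Delta)\leq2$, and let $\Delta'$ be the complementary disc. The images of $H_1(x^{-1}\Delta)$ and $H_1(x^{-1}\Delta')$ in $H_1(C,\QQ)$ are orthogonal complements. So the second has dimension at least $2g-2>2$. Hence there is an arc $c'\subset\Delta'$ such that $[v_{c'}]$ lies outside the first. This arc is adjacent to every vertex in $\Delta$. We conclude:
\begin{equation}\label{cone}
\text{if $b_1(x^{-1}\Delta)\leq2$, then all vertices in $\Delta$ lie in one component of $\cT$.}
\end{equation}

Call a circuit {\em essential} if its class in $H_1(C)$ is non-zero. By (\ref{cone}), an essential circuit determines a component of $\cT$. Two fundamental circuits of a spanning tree lie in a subgraph with $b_1\leq2$. So each spanning tree determines a component. If two spanning trees differ by exchanging one edge, we enlarge their union to a subgraph with $b_1=2$ that contains an essential circuit. This subgraph contains an essential fundamental circuit of either tree. Hence all spanning trees, and so all essential circuits, of a given basis determine the same component.

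An elementary Hurwitz move changes only one path, and some essential circuit avoids the corresponding edge. So the component does not depend on the basis. Finally, every vertex of $\cT$ comes from a circuit of length two in some basis.
\end{proof}

Let $\cH_h^*$ be the space of coverings in $\cH_h$ together with an unordered pair of distinct points in an unramified fibre over $\Aff^1$. Contracting a vertex $c$ of $\cT$ and normalising gives a point of $\cH^*_{g-1}$ and an isomorphism
\begin{equation}\label{stabiliser}
{\rm Stab}_B(c)/\langle\sigma_c\rangle\,\cong\,\pi_1(\cH^*_{g-1}).
\end{equation}
The kernel of $\pi_1(\cH_{g-1}^*)\to\pi_1(\cH_{g-1})$ consists of the {\em pushes} of $c$. These move $c$ along a loop whose monodromy preserves its pair of sheets.

\subsection*{The kernel of the lifting homomorphism}
Put $m=2g+2$ and choose a basis with labels
$$(n-1\ n),\,(n-1\ n),\,\dots,\,(2\,3),\,(2\,3),\,\underbrace{(1\,2),\dots,(1\,2)}_{m}.$$
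Let $a_1,\dots,a_m$ be the last $m$ paths. The half twists $\sigma_1,\dots,\sigma_{m-1}$ between consecutive ones generate a subgroup $\Br_m$ of $B$. Consider a disc around the first $2n-4$ paths and $a_1,\dots,a_j$. Let $B_j$ be its group of liftable braids, $\Sigma_j$ its preimage, and $\Mod_j=\Mod(\Sigma_j)$. We put $T_i=\lambda(\sigma_i)$.

\begin{Lemma}\label{generate}
For $g\geq3$, the group $B=B_m$ is generated by $B_{m-2}$ and $\Br_m$.
\end{Lemma}
\begin{proof}
The arcs $c$ and $c'$ of $\sigma_{m-1}$ and $\sigma_{m-3}$ form an edge of $\cT$, and an element of $\Br_m$ exchanges them. By Lemma \ref{transitive} and Proposition \ref{connected}, the group $B$ is generated by $\Br_m$ and the stabiliser of $c$. This stabiliser is generated by $\sigma_{m-1}$, $B_{m-2}$ and the pushes.

Let $F$ be the group generated by the meridians of the first $2n-4$ paths and of $a_1$. It surjects onto $\Sym_n$. By Schreier's lemma, the pushes are generated by those along loops in the groups $\langle F,\text{meridian of }a_j\rangle$ with $2\leq j\leq m-2$. Such a push is supported near the first $2n-4$ paths and $a_1,a_j,a_{m-1},a_m$. So it is conjugate under $\Br_m$ to an element of $B_4$.
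\end{proof}

\begin{Lemma}\label{presentation}
For $j\geq5$, the group $\Mod_j$ is generated by $\Mod_{j-1}$ and $T_{j-1}$. For $j\geq8$, it is the quotient of their free product by the relations
$$[T_{j-1},\Mod_{j-2}]=1,\qquad T_{j-1}T_{j-2}T_{j-1}=T_{j-2}T_{j-1}T_{j-2}.$$
\end{Lemma}
\begin{proof}
Consider the complex of non-separating systems of intervals from $b_1$ to $b_2$ in $\Sigma_j$ that are ordered in the same way at both ends. By Harr, Vistrup and Wahl \cite[Theorem C]{hvw}, it is $(2g'+\nu-5)/3$-connected. Here $g'$ is the genus of $\Sigma_j$, and $\nu\in\{1,2\}$ is the number of boundary circles containing $b_1$ or $b_2$. In our case $2g'+\nu=j$.

The group $\Mod_j$ is transitive on the $p$-simplices, and the simplex $\alpha(a_{j-p}),\dots,\alpha(a_j)$ has stabiliser $\Mod_{j-p-1}$. We apply Brown's theorem on groups acting on connected and on simply connected complexes \cite{br}. The orbit of edges contributes the generator $T_{j-1}$ and the commutation relations. The faces of the standard triangle are the images of the standard edge under $1$, $T_{j-2}$ and $T_{j-1}T_{j-2}$, up to inverting all twists. So the orbit of triangles contributes the braid relation.
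\end{proof}

\begin{Proposition}\label{kernel}
Assume $n\geq\min(g,3)+3$. Then $\lambda$ is surjective. Its kernel is the group $R$ generated by the braids $\sigma_c^e$ for all arcs $c$ of type $e=2,3$.
\end{Proposition}
\begin{proof}
We know that $R$ is normal and lies in $\ker\lambda$. First let $g\leq3$. Let $\cH'\supset\cH_g$ be the space of all $(C,p_1,\dots,p_n,x)$ such that $x$ has polar divisor $P=\sum p_i$. Since $n-1>2g-2$, this is the complement of $n$ subbundles of corank one in a vector bundle over $\mathcal M_{g,n}$. Pointed curves with automorphisms have codimension at least $2$, and we discard them.

A covering is determined by its branch divisor up to finitely many choices. So at a general point of a divisorial component of $\cH'-\cH_g$ exactly two branch points collide. The contracted arc has type $2$ or $3$, as the curve stays smooth. Hence the kernel of the surjection $B\to\pi_1(\cH')$ lies in $R$. Moreover $\lambda$ factors through $\pi_1(\cH')$.

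For general points we have $H^1(C,\OO(P-p_i-p_j-p_k))=0$, because $n-3\geq g$. So in a general fibre any three of the $n$ hyperplanes are independent. By Zariski's theorem their complement has fundamental group $\ZZ^n$. All fibres are smooth and non-empty, so \cite[Lemma 1.5]{no} gives an exact sequence
$$\ZZ^n\,\to\,\pi_1(\cH')\,\to\,\pi_1(\mathcal M_{g,n})\,\to\,1.$$
The $i$-th generator of $\ZZ^n$ rotates the polar part at $p_i$, so it maps to the $i$-th boundary twist or its inverse. These twists are a basis of the kernel of $\Mod(\Sigma)\to\pi_1(\mathcal M_{g,n})$. Thus $\pi_1(\cH')\cong\Mod(\Sigma)$, which settles the case $g\leq3$.

Now let $g>3$, so $n\geq6$. By the case of genus $3$, the map $B_8\to B/R$ factors through a homomorphism $s:\Mod_8\to B/R$. By the case of genus $2$ and Lemma \ref{presentation}, the map $B_7\to\Mod_7$ is surjective. So $s(\Mod_j)$ lies in the image of $B_j$ for $j=7,8$.

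Since $\sigma_{j-1}$ commutes with $B_{j-2}$, Lemma \ref{presentation} lets us extend $s$ to $\Mod_9,\dots,\Mod_m$ by $T_{j-1}\mapsto\sigma_{j-1}$. At each step $s(\Mod_j)$ remains in the image of $B_j$. We have $\lambda\circ s={\rm id}$, and $s$ is surjective by repeated use of Lemma \ref{generate}. So $\lambda$ induces an isomorphism $B/R\cong\Mod(\Sigma)$.
\end{proof}

\section{The monodromy of Severi varieties}\label{severisection}

Let $x,y$ be affine coordinates on a plane. Let $\cS_g$ be the space of irreducible nodal curves of degree $n$ and geometric genus $g$ for which $x$ is a simply branched covering of degree $n$, with simple poles, on the normalisation. We number the poles, so that there is a map $\cS_g\to\cH_g$. Let $\cS_g^*$ be the space of such curves with a marked node that does not lie over a branch point. It maps to $\cH_g^*$.

The Severi variety is smooth, and Harris \cite{ha} proved that it is irreducible. Its monodromy on the nodes is the full symmetric group. This is classical for rational curves, see \cite{ha}, and follows in general by smoothing some of their nodes. Moving a curve by projective transformations fixes its nodes and permutes its points at infinity arbitrarily. So $\cS_g$ and $\cS_g^*$ are connected, and $\pi_1(\cS_g)$ induces all permutations of the nodes.

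\begin{Lemma}\label{versal}
Let $C_0$ be a reduced plane curve of degree $n$ whose singularities are nodes and at most one tacnode or ordinary triple point. Then the space of curves of degree $n$ maps submersively to the product of the semiuniversal deformation spaces of these singularities.
\end{Lemma}
\begin{proof}
We need $H^1(C_0,\mathcal J(n))=0$ for the Jacobian ideal $\mathcal J$. Let $\mathfrak c$ be the conductor. The sheaf $\mathfrak c(k)$ is the direct image of $\omega(k-n+3)$ from the normalisation, so it has no $H^1$ for $k\geq n-2$. By Castelnuovo--Mumford regularity, $\mathfrak c(n)$ is globally generated. The vanishing follows because $\mathcal J$ has colength at most one in $\mathfrak c$.
\end{proof}

The next lemma is the heart of the proof. It says that a node can be moved along any loop, while the covering describes a contractible loop.

\begin{Lemma}\label{push}
Let $n\geq5$ and $0\leq h<\binom{n-2}{2}$.
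\begin{enumerate}
\item The image of $\pi_1(\cS_h^*)$ in $\pi_1(\cH_h^*)$ contains the kernel of $\pi_1(\cH_h^*)\to\pi_1(\cH_h)$.
\item The kernel of $\pi_1(\cS_h)\to\pi_1(\cH_h)$ induces all permutations of the nodes.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $\widetilde\cH\to\cH_h^*$ be the connected covering space defined by the image of $\pi_1(\cS_h^*)$. We fix a lift of $\cS_h^*$ to it. For (1) it suffices to find a section of $\widetilde\cH$ over one fibre of $\cH_h^*\to\cH_h$. We construct sections as follows. If a connected family $\cU$ in $\cS_h^*$ maps to a connected family in $\cH_h^*$, surjectively on $\pi_1$, then there is a unique section over the latter that agrees with the lift of $\cU$.

{\em Step 1: a family of fibres.}
Fix a general nodal curve $C'$ of degree $n-1$ and genus $h$. By the bound on $h$ it has a node $\nu$. Let $C^\circ$ be the part of its normalisation over the finite values of $x$ that are not branch points.

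For $q\in C^\circ$ and $\eps\neq0$ small, depending on $q$, add a new sheet and glue it crosswise to the sheet of $q$ along the segment with ends $x(q)\pm2\sqrt\eps$. This gives a covering in $\cH_h$. Over a small disc $\Delta_q$ around $x(q)$ it consists of $n-2$ discs and an annulus
$$\xi\eta=\eps,\qquad x=x(q)+\xi+\eta.$$
Such coverings arise when we add to $C'$ a line $l$ through $q$ and smooth the node of $C'\cup l$ at $q$, keeping all other nodes. The old branch points then move slightly as well. This does not affect homotopy classes, and we suppress it.

Let $\cF$ be the space of all $(q,\eps)$ together with a marked pair on the corresponding covering, lying over a point $z$. It is a family of fibres of $\cH_h^*\to\cH_h$. We will find a section over $\cF$. We cover $\cF$ by five open sets.
\begin{itemize}
\item[$\cA$:] $|z-x(q)|>2\sqrt{|\eps|}$, and both marked points lie on $C^\circ$.
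\item[$\cB$:] $|z-x(q)|>2\sqrt{|\eps|}$, one marked point is on the new sheet, and the other is a point $q'\in C^\circ$.
\item[$\cN_i$:] $z\in\Delta_q$, and exactly $i$ marked points lie on the annulus, for $i=0,1,2$.
\end{itemize}
In the sequence
$$\cN_2,\quad\cB,\quad\cN_1,\quad\cA,\quad\cN_0$$
only neighbours meet. The five sets and their four intersections are connected, since $C^\circ$ has monodromy group $\Sym_{n-1}$.

Each $\cN_i$ is a bundle over the curve that parametrises $q$ and $2-i$ further points in its fibre. Its fibre $\Phi_i$ is homotopy equivalent, by weighted scaling, to the complement of a curve in $\CC^2$. For $i=0,2$ the coordinates are $(z-x(q),\eps)$ and the curve is $\eps((z-x(q))^2-4\eps)=0$. For $i=1$ the coordinates are those of the marked point $(\xi,\eta)$ and the curve is $\xi\eta(\xi-\eta)=0$. The intersection of $\cN_i$ with a neighbour is a subbundle with connected fibres. So a section over this intersection extends to $\cN_i$ as soon as it extends over one fibre $\Phi_i$.

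{\em Step 2: the set $\cB$.}
Up to homotopy, $\cB$ is a circle bundle over $\{(q,q')\,|\,x(q)\neq x(q')\}$. For $(q,q')$ in a dense Zariski open subset, the line $l$ through these points meets $C'$ transversally in finite points. Smoothing $C'\cup l$ at $q$ and marking the node $q'$ gives a connected family $\cU_\cB$ in $\cS_h^*$. It surjects onto $\pi_1(\cB)$. We obtain a section over $\cB$, which we now extend.

{\em Step 3: the set $\cN_2$.}
Let $l$ be a general tangent line of $C'$. Near the tacnode, the deformations of $C'\cup l$ have the form $(y-r(x))^2=p(x)$ with $p$ monic of degree $4$. Consider those that keep all nodes and have
$$p\,=\,(x-z)^2\,((x-x_0)^2-4\eps).$$
By Lemma \ref{versal} they form a manifold on which $(z-x_0,\eps)$ is a submersion. Its general members form a connected family in $\cS_h^*$ that surjects onto $\pi_1(\Phi_2)$. This family meets $\cU_\cB$, as we see by moving $l$ to a nearby secant. So the section extends over $\cN_2$.

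{\em Step 4: the set $\cN_1$.}
Let $l$ be a general line through $\nu$, and choose one of the two branches of $C'$ at $\nu$. Write the triple point of $C'\cup l$ as $w_1w_2(w_1+w_2)=0$, where $w_1w_2=0$ is the union of $l$ and the chosen branch. Consider its deformation
\begin{equation}\label{triple}
(w_1w_2-\kappa)(w_1+w_2-\tau)\,=\,0,
\end{equation}
together with a point where the two components meet. The coordinates of this point can be chosen freely and determine $\kappa$ and $\tau$. By Lemma \ref{versal}, the plane curves that induce this deformation and keep all other nodes form, together with the chosen point, a manifold on which these two coordinates are a submersion.

No branch is vertical. So the coordinates $\xi,\eta$ on the annulus $w_1w_2=\kappa$ are unit multiples of $w_1,w_2$, and $(\xi,\eta)$ is a submersion as well. We obtain a connected family $\cU_1$ in $\cS_h^*$ that surjects onto $\pi_1(\Phi_1)$. Moving $l$ off $\nu$ shows that $\cU_1$ meets $\cU_\cB$. So the section extends over $\cN_1$, and it agrees with the lift of $\cU_1$ for both choices of the branch.

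{\em Step 5: the set $\cA$.}
Up to homotopy, $\cA$ is a bundle over the curve of unordered pairs in the fibres of $C^\circ$. Let $\cA_\nu$ be its fibre over the pair given by $\nu$. It is a circle bundle over $\{q\,|\,x(q)\neq x(\nu)\}$. Take a general line $l$ through a variable point $q$, smooth $C'\cup l$ at $q$, and mark $\nu$. This gives a connected family $\cU_\cA$ that surjects onto $\pi_1(\cA_\nu)$, and hence a section over $\cA_\nu$.

The intersection $\cA\cap\cN_1$ is a subbundle of $\cA$. Its fibre $\cA_\nu\cap\cN_1$ has two components, one for each branch on which $q$ can approach $\nu$. Over each of them $\cU_\cA$ meets the corresponding family $\cU_1$. So the sections over $\cA_\nu$ and over $\cN_1$ agree. Every loop in $\cA$ is homotopic to a route in $\cA\cap\cN_1$ followed by a route in $\cA_\nu$. Hence the section extends over $\cA$.

{\em Step 6: the set $\cN_0$.}
Let $l$ be a general line through a smooth point $q$ of $C'$ with $x(q)=x(\nu)$. Consider the deformations of $C'\cup l$ that keep all nodes except $q$, and mark $\nu$. Here $\eps$ is the smoothing parameter, and $z-x(q)$ varies when $l$ moves. So these two functions form a submersion. The resulting family meets $\cU_\cA$, and the section extends over $\cN_0$ as in Step 3. This proves (1).

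For (2), fix a small $\kappa\neq0$ in (\ref{triple}) and let $\tau$ run around the boundary of a small disc centred at $2\sqrt\kappa$. This exchanges two nodes. The covering is defined and simply branched over the whole disc, so the loop is trivial in $\cH_h$. Thus the kernel induces a normal subgroup of the symmetric group that contains a transposition.
\end{proof}

\begin{Theorem}\label{severi}
For $n\geq3$ and $0\leq g\leq\binom{n-2}{2}$, the map $\pi_1(\cS_g)\to\pi_1(\cH_g)=B$ is surjective.
\end{Theorem}
\begin{proof}
If $g\leq2$, then $n>2g-2$. So $\cS_g$ is a dense open subset of the vector bundle over $\cH_g$ whose fibre is the space $H^0(C,\OO(P))$ of possible functions $y$. The assertion follows.

Let $g\geq3$, so that $n\geq5$, and assume the theorem for $h=g-1$. By Lemma \ref{push}(2), the group $\pi_1(\cS_h^*)$ surjects onto $\pi_1(\cH_h)$. By Lemma \ref{push}(1), it surjects onto $\pi_1(\cH_h^*)$.

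Let $\Pi\subset B$ be the image of $\pi_1(\cS_g)$. Smoothing the marked node exhibits $\cS_h^*$ as a smooth connected divisor in a partial compactification of $\cS_g$. Call a vertex of $\cT$ {\em realised} if it is contracted along some route from the base point to this divisor. The realised vertices form one orbit of $\Pi$. If $c$ is realised, then a loop around the divisor gives $\sigma_c$, and loops along the divisor give all of $\pi_1(\cH_h^*)$. By (\ref{stabiliser}), the group $\Pi$ contains the stabiliser of $c$ in $B$.

Smoothing two nodes of a general curve in $\cS_{g-2}$ shows that some edge of $\cT$ has both ends realised. So every realised vertex has a realised neighbour. Its stabiliser is transitive on its neighbours by Lemma \ref{transitive}, so all of them are realised. By Proposition \ref{connected} every vertex is realised. Thus $\Pi$ is transitive on the vertices and contains a stabiliser, and $\Pi=B$.
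\end{proof}

\section{The braid monodromy group}\label{mainsection}

We return to the generic projection of Section \ref{projections}.

\begin{Theorem}\label{main}
If $X$ is not exceptional, then every arc of type $2$ vanishes at a node of $D$, every arc of type $3$ vanishes at a cusp of $D$, and $\Gamma=\lambda^{-1}(M)$.
\end{Theorem}
\begin{proof}
The curve $C$ spans a space of dimension at least $3$. So $n\geq3$, and Castelnuovo's bound gives $g\leq(n-2)^2/4$. It follows that $g\leq\binom{n-2}{2}$ and $n\geq\min(g,3)+3$.

The curves in $\cS_g$ whose dual forms a generic triple with $o^\vee$ and $\ell_0$ make up a Zariski open subset. By Proposition \ref{compare} it contains the plane model of $C$. Its fundamental group surjects onto $\pi_1(\cS_g)$, and hence onto $B$ by Theorem \ref{severi}. By Pl\"ucker's formulae, the dual curves in this family have
$$2(n-2)(n-3)+2g(2n+g-7)\ \text{ nodes}\qquad\text{and}\qquad3(n+2g-2)\ \text{ cusps.}$$
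By Remark \ref{deform}, the arcs that vanish at nodes of $C^\vee$ form a $B$-invariant set of arcs of type $2$. The cusps give a $B$-invariant set of arcs of type $3$. Both sets are non-empty, except that there are no arcs of type $2$ for $n=3$. By Lemma \ref{transitive} they contain all arcs of these types.

By Proposition \ref{compare}, all these arcs are vanishing arcs of $D$. So $\Gamma$ contains $\ker\lambda$ by Proposition \ref{kernel}, and the last assertion follows.
\end{proof}

For the applications we let mapping classes of $\Sigma$ permute the boundary circles. By an {\em interval} we mean an embedded interval in $\Sigma$ that joins two different points $b_i$, $b_j$. Let $\Br_n(C)$ be the braid group of $C$, based at $P$. A braid $\beta\in\Br_n(C)$ has a class $[\beta]\in H_1(C)$. The braids of class zero are generated by the half twists along intervals, because the $n$-th symmetric power of $C$ has fundamental group $H_1(C)$. These braids also play a central role in \cite{bs}.

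\begin{Lemma}\label{halftwists}
Assume that $X$ is not exceptional. Every interval has the form $\alpha(a)$. The braid $\rho_a$ lifts to a half twist along $\alpha(a)$, up to sign and boundary twists. The set $\cV$ is invariant under all half twists.
\end{Lemma}
\begin{proof}
Every transposition is a label, $\Mod(\Sigma)$ is transitive on the intervals with given ends, and $\lambda$ is surjective. This proves the first assertion. Modulo the full twist, $\rho_a$ is obtained by moving $o$ inside $\ell$ along the meridian of $a$. Then $P=f^{-1}(o)$ performs a half twist along $\alpha(a)$. We can avoid the finitely many points $o\in\ell$ for which $(D,o,\ell)$ is not generic. So Remark \ref{deform} gives the last assertion.
\end{proof}

\subsection*{Simply connected surfaces}
Let $U\Sigma$ and $UC$ be the unit tangent bundles. An oriented simple closed curve $v\subset\Sigma$ has a tangential lift $\vec v\in H_1(U\Sigma)$, and $T_u(\vec v)=\vec v+\langle v,u\rangle\vec u$. Let $S$ be the circle bundle of $K_X^{-1}$ and put
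$$A\,=\,H_1(S|_{\Xaff},\ZZ).$$
The differential of $s_0/s_1$ identifies $S|_\Sigma$ with $U\Sigma$. Up to homotopy, $\Xaff$ is obtained from $\Sigma$ by attaching Lefschetz thimbles. In the local model $z_1^2+z_2^2$ one sees that the tangential lift of a vanishing cycle extends to a section of $S$ over its thimble. Hence
\begin{equation}\label{groupA}
A\,=\,H_1(U\Sigma)/\langle\vec v\,|\,v\in\cV\rangle.
\end{equation}

An {\em $r$-spin structure} is a homomorphism $\phi:H_1(UC)\to\ZZ/r$ that sends the fibre to $1$. Let $\Mod(C)[\phi]$ be its stabiliser. A non-separating curve $v$ with $\phi(\vec v)=0$ is called {\em admissible}. We use three known results for $g\geq5$.
\begin{itemize}
\item[(S1)] The group $\Mod(C)[\phi]$ is transitive on the oriented non-separating curves with a given value of $\phi$. There are pairs of curves that meet once and have any prescribed values. The admissible curves span $H_1(C)$. These are instances of the change of coordinates principle, see \cite{sa} and \cite{cs}.
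\item[(S2)] For $r=2g-2$, the group $\Mod(C)[\phi]$ is generated by the twists along $2g$ admissible curves \cite{cs}. By (S1) it has no coinvariants on $H_1(C)$, so these curves form a basis of $H_1(C)$.
\item[(S3)] Let $X$ be simply connected and embedded by $|\cL|$, where $\cL$ is the product of a $6$-jet ample and a very ample line bundle. Let $\phi$ be the spin structure given by the maximal root of $K_X\otimes\cL$. Then $M$ has image $\Mod(C)[\phi]$ in $\Mod(C)$, and the vanishing cycles in $C$ are exactly the admissible curves \cite[Theorem A and its corollaries]{bs}.
\end{itemize}
A product of seven very ample line bundles is as in (S3). A surface as in (S3) contains no plane curve, so it is not exceptional. It has $g\geq6$, because $|\cL|$ contains an integral curve with a point of multiplicity $4$.

\begin{Theorem}\label{explicit}
Let $X$ be as in {\rm(S3)}. For a non-separating arc $c$ of type $1$, the following are equivalent.
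\begin{enumerate}
\item The half twist $\sigma_c$ lies in $\Gamma$.
\item The two meridians at the ends of $c$, joined along $c$, are equal in $\pi_1(\Aff^2-D)$.
\item The class of $\vec v_c$ in $A$ is zero.
\end{enumerate}
The group $\Gamma$ is generated by these half twists and the braids $\sigma_c^e$ for all arcs $c$ of type $e=2,3$.
\end{Theorem}
\begin{proof}
All vanishing arcs of type $1$ are non-separating, so the last assertion follows from Theorem \ref{main}. The theorem of Zariski and van~Kampen shows that (1) implies (2).

Assume (2). The quotient of the two meridians is a figure eight around the ends of $c$, which has rotation number zero. It lifts to $v_c$, so $\vec v_c$ is represented by the vector field $\partial/\partial x$ along this lift. The lift is contractible in $\Xaff-f^{-1}(D)$. There $\partial/\partial x$ extends to a section of $S$, namely the pull-back of the constant bivector field on $\Aff^2$. This gives (3).

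For the remaining implication, let $\mu_i\in H_1(U\Sigma)$ be the $i$-th boundary circle with a vector field that extends over $p_i$. Let $H$ be the quotient of $H_1(U\Sigma)$ in which all $\mu_i$ are identified with one class $\mu$. This class has infinite order since $g\neq1$, and $H/\mu=H_1(UC)$. Checking on half twists and point pushes, we see that $\beta\in\Br_n(C)$ acts on $H$ by
\begin{equation}\label{translation}
\vec v\,\mapsto\,\vec v\pm\langle v,[\beta]\rangle\,\mu.
\end{equation}

Let $\widehat M\subset\Mod(C,P)$ be generated by the image of $M$ and the half twists. It preserves $\cV$ by Lemma \ref{halftwists}. Its intersection with $\Br_n(C)$ is the preimage of a subgroup $\Theta\subset H_1(C)$ that is invariant under $\Mod(C)[\phi]$. By (S1), the ideal $\langle v,\Theta\rangle=e\ZZ$ is the same for all admissible $v$. We claim that for $v\in\cV$
\begin{equation}\label{criterion}
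\beta v\in\cV\quad\Longleftrightarrow\quad e\text{ divides }k:=\langle v,[\beta]\rangle.
\end{equation}
Every class orthogonal to $v$ is the class of a braid disjoint from $v$. So if $e$ divides $k$, then $\beta$ is an element of $\widehat M$ times a braid that fixes $v$. Conversely, let $\beta v\in\cV$. Then $T_{\beta v}T_v^{-1}=\beta\cdot T_v\beta^{-1}T_v^{-1}$ is a braid in $\widehat M$ of class $\pm k[v]$. Pairing it with an admissible curve that meets $v$ once shows that $e$ divides $k$.

An oriented admissible curve $v$ in $C$ has a representative in $\cV$ by (S3). By (\ref{translation}) and (\ref{criterion}), the tangential lift of this representative is a well defined element $\psi(v)\in H/e\mu$. It satisfies $\psi(T_uv)=\psi(v)+\langle v,u\rangle\psi(u)$.

We show that $\psi$ extends to a homomorphism on $\ker\phi$. Lift $\phi$ to a $(2g-2)$-spin structure $\tilde\phi$, and choose curves for $\tilde\phi$ as in (S2). Let $\Psi:H_1(C)\to H/e\mu$ be the linear map that agrees with $\psi$ on these curves. The function $\zeta(v)=\psi(v)-\Psi([v])$ satisfies the same formula as $\psi$ and vanishes on the generating curves. So it is invariant under $\Mod(C)[\tilde\phi]$. By (S1) it depends only on $\tilde\phi(\vec v)\in r\ZZ/(2g-2)\ZZ$. Applying the formula to two curves that meet once shows that this dependence is additive. Thus $\psi=\Psi+\zeta$ is linear on $\ker\phi$. In other words, the span of the classes $\vec v$, $v\in\cV$, in $H/e\mu$ injects into $H_1(UC)$.

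Now assume (3). By (\ref{groupA}) the curve $v_c$ is admissible, so $v_c=\beta v$ with $v\in\cV$. The difference $\vec v_c-\vec v=\pm k\mu$ lies in the span just considered and maps to zero in $H_1(UC)$. So $e$ divides $k$, and $v_c\in\cV$ by (\ref{criterion}). Then $\lambda(\sigma_c)\in M$, and Theorem \ref{main} gives (1).
\end{proof}

The group $A$ is closely related to the group $\ZZ^2/\Lambda$ of \cite[Definition 1.4]{adky}, which suggested condition (3).

\begin{Corollary}\label{full}
Let $X$ be as in {\rm(S3)}. Then $\Gamma=B$ if and only if $K_X$ and $\cL$ are part of a basis of $H^2(X,\ZZ)$.
\end{Corollary}
\begin{proof}
Every non-separating curve in $\Sigma$ is some $v_c$, since $\lambda$ is surjective. The twists along these curves generate $\Mod(\Sigma)$, and their tangential lifts span $H_1(U\Sigma)$. So $\Gamma=B$ if and only if $A=0$.

Removing the preimage of $H_{s_1}$ from $S$ gives an exact sequence
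$$H_2(S)\,\to\,\ZZ\,\to\,A\,\to\,H_1(S)\,\to\,0,$$
where the first map is intersection with $\cL$. By the Gysin sequence, $H_1(S)$ is the cokernel of $K_X:H_2(X)\to\ZZ$, and $H_2(S)$ maps onto its kernel. Hence $A=0$ if and only if $(K_X,\cL):H_2(X)\to\ZZ^2$ is surjective.
\end{proof}

\section{The fundamental groups}\label{pionesection}

Put $G=\pi_1(\Aff^2-D)$. By a meridian in $G$ we mean any conjugate of the meridian of a path. The subgroup $\Caff$ of \cite{li} is normally generated by the relations in the next theorem. The first of them is the subject of \cite[Conjecture 1.3]{adky}. The proof is modelled on the calculations in Moishezon's quotient $\tilde B_n$ of the braid group, see \cite[Section 3]{adky}.

\begin{Theorem}\label{relations}
Assume that $X$ is neither exceptional nor a scroll, and that $g\geq2$. Then two meridians in $G$ commute if their transpositions are disjoint. They satisfy the braid relation if their transpositions share exactly one letter.
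\end{Theorem}
\begin{proof}
We have $n\geq5$ by Castelnuovo's bound.

{\em Step 1: the meridian of $a$ in $G$ depends only on $\alpha(a)$.}
Suppose that $\alpha(a)=\alpha(a')$. By (CH) there is a $\beta\in B$ with $\beta a=a'$, and $\lambda(\beta)$ fixes $\alpha(a)$. The stabiliser of $a$ surjects onto that of $\alpha(a)$. Indeed, up to renumbering this is the map $B_{m-1}\to\Mod_{m-1}$, which is surjective by Proposition \ref{kernel} in genus $g-1$ and Lemma \ref{presentation}. So we can choose $\beta\in\ker\lambda\subset\Gamma$, and $\Gamma$ acts trivially on $G$.

We write $\mer(\alpha)\in G$ for the meridian attached to an interval $\alpha$. It has the following properties.
\begin{itemize}
\item[(a)] It is unchanged when an element of $M$ is applied to $\alpha$.
\item[(b)] Conjugation by $\mer(\gamma)$ applies to $\alpha$ a half twist along $\gamma$, up to sign and boundary twists. This follows from Lemma \ref{halftwists}, as the boundary loop is central in $G$. In particular, every meridian is some $\mer(\alpha)$.
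\item[(c)] A boundary twist $T$ induces an automorphism $\mer(\alpha)\mapsto\mer(T\alpha)$ of $G$, since a braid lifting to $T$ normalises $\Gamma=\lambda^{-1}(M)$.
\item[(d)] The theorem holds for intervals with disjoint interiors. Indeed, by (CH) and the surjectivity of $\lambda$ they come from two disjoint paths. These form an arc of type $2$ or $3$, which is vanishing.
\end{itemize}

{\em Step 2: intervals with four distinct ends that cross once have commuting meridians.}
By Zak's theorem \cite{za}, the vanishing cycles are homologous to zero in $C$ only for scrolls, the plane and Veronese surfaces. So there is a non-separating $v\in\cV$. Choose disjoint intervals $\alpha,\beta$ that each cross $v$ once. Then $T_v\alpha$ crosses $\beta$ once, and their meridians commute by (a) and (d).

Any two pairs that cross once differ in $(C,P)$ by a braid. By moving a fifth point in the complement of the pair, we can give this braid class zero. So the pairs differ in $\Sigma$ by half twists and boundary twists, and we conclude by (b) and (c).

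{\em Step 3.}
Let $\alpha,\gamma,\gamma'$ be intervals that start at one point and are otherwise disjoint. Call their meridians $t,y,z$. Then $u=yzy^{-1}$ and $u'=y^{-1}zy$ belong to intervals that join the other ends of $\gamma$ and $\gamma'$ and cross $\alpha$ at most once. So both commute with $t$. The relation $yzy=zyz$ gives $uu'^{-1}=z^{-2}y^2$ and $u^{-1}u'=y^2z^{-2}$. Hence
\begin{equation}\label{squares}
y^{\pm2}\,t\,y^{\mp2}\,=\,z^{\pm2}\,t\,z^{\mp2}.
\end{equation}

{\em Step 4.}
Let $\alpha$ join $b_1$ to $b_2$, and let $\beta$ join $b_3$ to $b_4$ or to $b_2$. We prove both relations together by induction on the number $k$ of interior crossings. The case $k=0$ is (d).

For $k>0$, take the crossing closest to $b_3$ on $\beta$, and push $\alpha$ from there along $\beta$ and over the third boundary circle. The resulting interval $\alpha'$ has $k-1$ crossings. Let $\gamma$ run from $b_1$ alongside $\alpha'$ to $b_3$. The square of the half twist along $\gamma$, or its inverse, carries $\alpha'$ back to $\alpha$, up to a power $T$ of the first boundary twist. So
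$$\mer(T\alpha)\,=\,\mer(\gamma)^{\pm2}\,\mer(\alpha')\,\mer(\gamma)^{\mp2}.$$
Starting at $b_5$, travel in the complement of $\beta$ until we approach $\alpha'\cup\gamma$, and then follow it to $b_1$. This gives an interval $\gamma'$ that meets $\alpha'\cup\gamma$ only in $b_1$ and crosses $\beta$ at most $k-1$ times. By (\ref{squares}) we may replace $\gamma$ by $\gamma'$ in the last formula. By induction, $\mer(\gamma')$ commutes with $\mer(\beta)$. So the pair $(\mer(T\alpha),\mer(\beta))$ is conjugate to $(\mer(\alpha'),\mer(\beta))$ and satisfies the required relation. Since $T$ fixes $\beta$, we can remove $T$ by (c).
\end{proof}

Let $\Xgalaff$ be the part of the Galois closure of $f$ over $\Aff^2$. Liedtke \cite{li} attaches to a group $\pi$ a group $\widetilde{\mathcal K}(\pi,n)$. It is a central extension of $\ker(\pi^n\to\pi^{\rm ab})$ with kernel $H_2(\pi,\ZZ)$. For his good generic projections he proves $\pi_1(\Xgalaff)/\Caff\cong\widetilde{\mathcal K}(\pi_1(\Xaff),n)$.

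\begin{Corollary}\label{liedtke}
For every good generic projection in the sense of \cite{li}, the group $\Caff$ is trivial and
$$\pi_1(\Xgalaff)\,\cong\,\widetilde{\mathcal K}(\pi_1(\Xaff),n).$$
Moreover, $G$ is virtually solvable if and only if $\pi_1(X)$ is.
\end{Corollary}
\begin{proof}
The line bundles considered there generate $3$-jets at every point and $2$-jets at every pair of points. So $X$ contains no line or plane curve, and $h^0(\cL)\geq12$. Surfaces with $g\leq1$ are planes, scrolls, Veronese or del Pezzo surfaces, and these are thereby excluded. Thus Theorem \ref{relations} applies and gives the first assertion.

Let $Q\subset G$ be generated by the squares of all meridians. By Theorem \ref{relations}, the identity (\ref{squares}) holds for all meridians $t,y,z$ whose transpositions are distinct and have a common letter. Let $y$ and $y'$ have the same transposition. Then $y^2$ and $y'^2$ act in the same way on all meridians with a different transposition, and these generate $G$. So $y^2y'^{-2}$ is central. It follows that $Q$ is nilpotent of class at most two.

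The group $G/Q$ contains $\pi_1(\Xgalaff)$ with finite index, and $\pi_1(\Xaff)$ is a central extension of $\pi_1(X)$, see \cite{li}. So $G$ is virtually solvable if $\pi_1(X)$ is. The converse was observed in \cite{li}: the group $\pi_1(X)$ is a subquotient of $G$.
\end{proof}

\section{Examples}\label{examples}

\subsection*{Surfaces that are not exceptional}
By Lemma \ref{planecurves}, Theorem \ref{main} applies to every surface with $N\geq4$ that has only finitely many plane curves. This includes any surface embedded by the third or a higher power of a very ample line bundle, whatever its fundamental group. It also applies to all smooth complete intersections with $N\geq4$, since their hyperplane sections have isolated singularities \cite[Section 7]{fl}.

\subsection*{Two surfaces with the same braid monodromy group}
Let $X_1$ and $X_2$ be the plane blown up in one and in two points. Let $h$ be the class of a line and $E_i$ the exceptional curves, and put
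$$\cL_1=40h-13E_1,\qquad\cL_2=50h-30E_1-13E_2.$$
In both cases $-K$ and $\cL_i+6K$ are ample on a smooth toric surface, hence very ample. In both cases $\cL_i^2=1431$ and $K\cdot\cL_i=-107$, so that $d=4186$. Moreover $K$ and $\cL_i$ are part of a basis of $H^2(X_i,\ZZ)$. By Corollary \ref{full} and (CH), the two braid monodromy groups are conjugate subgroups of finite index in $\Br_{4186}$. Yet $X_1$ and $X_2$ have different Euler numbers.

\subsection*{Exceptional surfaces}
Neither half of Definition \ref{exceptional} can be dropped. For a smooth surface in $\PP^3$, Moishezon \cite{mo} found $G\cong\Br_n$, with meridians corresponding to half twists. If the conclusion of Theorem \ref{main} held for such a surface with $n\geq6$, then the proof of Theorem \ref{relations} would apply. But half twists along arcs that cross once do not commute in $\Br_n$. For the Veronese surface there are arcs of type $2$, while $D$ is a sextic with nine cusps and no node.

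Our method does not decide the remaining cases.

\begin{Question}
Does the conclusion of Theorem \ref{main} hold for all exceptional surfaces with $N\geq4$, other than the Veronese surface and its projection to $\PP^4$?
\end{Question}

\end{document}
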